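\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nx}{\nabla_x}
\newcommand{\sm}{\sqrt{\mu}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nm}[1]{\Vert #1\Vert}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\begin{document}
\title[Diffusive expansion of every order]{Diffusive Expansion of Every Order for the Boltzmann Equation in 3D Convex Domains}
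\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady hard-sphere Boltzmann equation with diffuse reflection in a smooth strictly convex domain of $\R^3$. Near every nondegenerate steady Navier--Stokes--Fourier flow, of any size, we construct a nonnegative solution. We justify its expansion into interior solutions and boundary layers with geometric correction to every order in the Knudsen number, in weighted $L^\infty$ norms. The main step is to bound all tangential derivatives in the $\e$-Milne problem uniformly in $\e$. To do so, we identify a class of conormal functions that is preserved both by the curved characteristics and by the nonlinear collision operator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Formulation}

Let $\Omega\subset\R^3$ be a bounded convex domain whose boundary is smooth and has positive definite second fundamental form. Let $n(y)$ be the \emph{inward} unit normal at $y\in\p\Omega$. The density $F^\e(x,v)$ of a gas with Knudsen number $\e$ satisfies
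\begin{equation}\label{boltzmann}
\left\{\begin{aligned}
&\e v\cdot\nx F^\e=Q(F^\e,F^\e)\quad\text{in }\Omega\times\R^3,\qquad\iint_{\Omega\times\R^3}F^\e=|\Omega|,\\
&F^\e(y,v)=M^\e(y,v)\int_{v'\cdot n<0}F^\e(y,v')|v'\cdot n|\ud v'\quad\text{for }y\in\p\Omega,\ v\cdot n>0.
\end{aligned}\right.
\end{equation}
Here $Q$ is the symmetric bilinear hard-sphere operator,
\[
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|(v-v_*)\cdot\omega|\big(F(v')F(v'')-F(v)F(v_*)\big)\ud\omega\ud v_*,
\]
with $v'=v+((v_*-v)\cdot\omega)\omega$ and $v''=v+v_*-v'$. The wall Maxwellian is
\[
M^\e=\frac{1}{2\pi(1+\e\theta_w)^2}\exp\Big(-\frac{|v-\e u_w|^2}{2(1+\e\theta_w)}\Big),
\]
where $u_w$ and $\theta_w$ are smooth on $\p\Omega$ and $u_w\cdot n=0$. They need not be small.

Let $\mu=(2\pi)^{-3/2}\ue^{-|v|^2/2}$, and write $F^\e=\mu+\e\sm f^\e$ and $M^\e=\sqrt{2\pi}(\mu+\e\sm r^\e)$. Define
\begin{gather*}
\Gamma(f,g)=\mu^{-1/2}Q(\sm f,\sm g),\qquad Lf=-2\Gamma(\sm,f),\qquad[f]=\frac1{|\Omega|}\iint_{\Omega\times\R^3}f\sm,\\
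\ell f=\sqrt{2\pi}\int_{v\cdot n<0}f\sm\,|v\cdot n|\ud v,\qquad \B f=(f-\sm\,\ell f)\big|_{v\cdot n>0}.
\end{gather*}
The operators $\ell$ and $\B$ always act on the trace at the wall. Then \eqref{boltzmann} becomes
\begin{equation}\label{perturbation}
E(f^\e)=0,\qquad E_w(f^\e)=0,\qquad[f^\e]=0,
\end{equation}
where
\[
E(f)=\e v\cdot\nx f+Lf-\e\Gamma(f,f),\qquad E_w(f)=\B f-r^\e(1+\e\ell f).
\]
We use the norms $\nm{f}_m=\operatorname{ess\,sup}\br{v}^m|f|$, where $\br v=(1+|v|^2)^{1/2}$. A solution is a function with $\nm f_3<\infty$ that is absolutely continuous along almost every characteristic and satisfies the equations almost everywhere. Our aim is to describe $f^\e$ up to an arbitrary power of $\e$.

\subsection{Main Result}

Let $U_0=(u_0,\theta_0)$ be a smooth solution of the Navier--Stokes--Fourier system
\begin{equation}\label{nsf}
\left\{\begin{aligned}
&u_0\cdot\nx u_0-\nu_*\Delta u_0+\nx\pi_0=0,\quad\nx\cdot u_0=0,\quad u_0\cdot\nx\theta_0-\kappa_*\Delta\theta_0=0\quad\text{in }\Omega,\\
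&(u_0,\theta_0)=(u_w,\theta_w)\quad\text{on }\p\Omega,
\end{aligned}\right.
\end{equation}
with the constants $\nu_*,\kappa_*>0$ of Section \ref{sec interior}. We call $U_0$ \emph{nondegenerate} if $u=0$ is the only divergence-free $u\in H^1_0(\Omega)$ for which $u_0\cdot\nx u+u\cdot\nx u_0-\nu_*\Delta u$ is a gradient. For example, such a solution exists for small $u_w$ and arbitrary $\theta_w$. For $U=(u,\theta)\in\R^4$ put
\[
\chi_U=\Big(u\cdot v+\theta\,\frac{|v|^2-5}{2}\Big)\sm,
\]
and let $f_0=\chi_{U_0}+c_0\sm$, where the constant $c_0$ is fixed by $[f_0]=0$.

For $x$ near the wall, let $y$ be the closest boundary point, $d=|x-y|$ and $\eta=d/\e$. Let $\xi=v\cdot n(y)$ be the normal velocity and $p\in\R^2$ the tangential velocity. Let $\psi(d)$ be a cut-off equal to $1$ near the wall. We use the commuting vector fields
\begin{equation}\label{fields}
Z=\big(\p_{y_1},\ \p_{y_2},\ \eta\p_\eta,\ \xi\p_\xi,\ p\cdot\nabla_p,\ p^\perp\cdot\nabla_p\big).
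\end{equation}

\begin{theorem}\label{main}
Let $U_0$ be a nondegenerate smooth solution of \eqref{nsf}. There are $\delta_0,\e_0,a>0$ such that the following hold for $0<\e\le\e_0$.
\begin{enumerate}
\item The problem \eqref{perturbation} has exactly one solution with $\nm{f^\e-f_0}_3\le\delta_0$, and $F^\e\ge0$.
\item The recursion of Section \ref{sec matching} defines interior solutions $f^\e_k(x,v)$ and boundary layers $g^\e_k(y,\eta,v)$ for all $k\ge1$. Each step solves one linearized Navier--Stokes--Fourier system \eqref{linear nsf} and one $\e$-Milne problem \eqref{milne}. For all $k$, $m$ and $\alpha$,
\[
\sup_{0<\e\le\e_0}\Big(\nm{\p^\alpha_{x,v}f^\e_k}_m+\nm{\ue^{a\eta}Z^\alpha g^\e_k}_m\Big)<\infty.
\]
\item For all $N,m\ge0$ there is a constant $C(N,m)$ such that, for all sufficiently small $\e$,
\begin{equation}\label{expansion}
\Big\Vert f^\e-f_0-\sum_{k=1}^N\e^k\Big(f_k^\e(x,v)+\psi(d)\,g_k^\e\big(y,\tfrac d\e,v\big)\Big)\Big\Vert_m\le C(N,m)\,\e^{N+1}.
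\end{equation}
\end{enumerate}
\end{theorem}

As is usual with geometric correction, the coefficients depend on $\e$, and we do not claim that they are power series in $\e$. The splitting into a fluid part and a layer is nevertheless intrinsic. We write $O(\e^\infty)$ for a quantity that is $O(\e^N)$ for every $N$.

\begin{corollary}\label{splitting}
We have $f^\e=f^\e_{\rm in}+\e\psi g^\e_{\rm bl}+O(\e^\infty)$ in every norm $\nm\cdot_m$, where $f^\e_{\rm in}$ and $g^\e_{\rm bl}$ obey the bounds stated for $f^\e_k$ and $g_k^\e$ in Theorem \ref{main}(2). These properties determine $f^\e_{\rm in}$ and all its derivatives up to $O(\e^\infty)$ on $\overline\Omega\times\R^3$. Moreover, $E(f^\e_{\rm in})=O(\e^\infty)$ on $\overline\Omega\times\R^3$.
\end{corollary}

\subsection{Background and Methods}

The description of a slightly rarefied gas by a Hilbert expansion and Knudsen layers is the basis of slip-flow theory; see Sone \cite{Sone} for the formal construction. Without a boundary, the diffusive expansion was justified to every order by Guo \cite{Guo06}. Expansions of high order are also available for flat walls \cite{ELM,GHW}.

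At a curved wall, the classical construction \cite{BLP,Sone} treats the centrifugal term as a source for the next layer, and this source is unbounded at grazing velocities. Wu and Guo \cite{WG} showed that the classical expansion fails in $L^\infty$ for neutron transport in a disk. They repaired it by keeping the centrifugal term in the Milne problem, which is the geometric correction. Wu \cite{Wu16} did the same for the Boltzmann equation. A Milne problem with a force had been studied earlier in \cite{CME}.

When the curvature varies, each new order of the expansion requires one more tangential derivative of the corrected layer. Our starting point is the paper of Guo and Wu \cite{GW}. They bounded the first tangential derivative by $C|\ln\e|^8$ and deduced the diffusive limit of neutron transport in 2D convex domains. Their method was extended to three dimensions in \cite{GW3} and to the Boltzmann equation in \cite{Wu18,WO}. For \eqref{boltzmann} with small data, Wu and Ouyang \cite{WO} proved $f^\e-f_0=O(\e^{1/3-\delta})$ in $L^\infty$, with Gaussian weights where ours are polynomial. In general smooth domains, Esposito, Guo, Kim and Marra \cite{EGKM} obtained the rate $\e^{1/2}$ in $L^2$, and they pointed to the regularity of the layers as the obstacle to higher orders. Later work treats non-convex domains in $L^2$ \cite{GWL2,OW23} and neutron transport in polygons \cite{OW26}. To our knowledge, no expansion of arbitrary order has been justified for the Boltzmann equation at a wall of variable curvature.

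The estimates of \cite{GW} weight the normal derivative by the kinetic distance of \cite{GKTT}. We use instead the weaker derivatives \eqref{fields}, which can be iterated. Such conormal derivatives are a standard tool for fluid boundary layers; see for instance \cite{MR}. Three observations make them work here.

First, once a characteristic is cut at its turning point, it can be parametrized by formulas that contain no subtraction of variable quantities. All $Z$-derivatives then pass through the transport operator uniformly in $\e$ (Lemma \ref{characteristics}). This step uses strict convexity.

Second, the class is preserved by $\Gamma$, although $\xi\p_\xi$ is not a symmetry of collisions. This field has four linear lifts tangent to the collision manifold. Conservation of energy implies that at each point at least one of them is conormal (Lemma \ref{nonlinear}).

Third, we freeze the centrifugal force at the wall. The resulting error contains $\p_\xi$, but the Milne equation turns it into a conormal derivative (Lemma \ref{layer corrector}). Hence each step of the construction gains a full power of $\e$.

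With approximate solutions of every order, any polynomial loss in the remainder estimate is acceptable. We obtain such an estimate from the $L^2$--$L^\infty$ method of \cite{Guo10,EGKM} and a compactness argument based on the moment method of \cite{BGL}.

\subsection{Notation and Structure}

Constants, including those implicit in $\lesssim$ and $O(\cdot)$, are independent of $\e$. We usually omit the superscript $\e$. The inner product of $L^2(\R^3)$ is $(\cdot,\cdot)$. The orthogonal projection onto $\N=\operatorname{span}\{1,v,|v|^2\}\sm$ is $P$, and $f^\perp=f-Pf$. We fix a smooth $\vartheta:[0,\infty)\to[0,1]$ with $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$.

We use the following classical facts \cite{CIP,GPS}. The operator $L=\nu-K$ is self-adjoint with null space $\N$, the collision frequency $\nu(v)$ is comparable to $\br v$, $K$ is compact on $L^2$, and $(Lf,f)\gtrsim(\nu f^\perp,f^\perp)$. Also $P\Gamma=0$, and with $\nm g_\nu=\nm{\nu^{1/2}g}_{L^2}$,
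\begin{equation}\label{gamma bounds}
\nm{\nu^{-1}\Gamma(f,g)}_m\lesssim\nm f_m\nm g_m,\qquad\nm{\nu^{-1/2}\Gamma(f,g)}_{L^2}\lesssim\nm f_3\nm g_\nu.
\end{equation}
The first bound also holds for the gain part $\Gamma^+$. Finally, $\Gamma$ and $L^{-1}:\N^\perp\to\N^\perp$ act continuously on Schwartz functions.

Section 2 constructs the expansion, using two results proved in Section 3. Section 4 contains the remainder estimate, and Section 5 proves Theorem \ref{main} and Corollary \ref{splitting}.

\section{Asymptotic Analysis}

\subsection{Interior Expansion}\label{sec interior}

Let $\cI$ be the class of $\e$-dependent smooth functions on $\overline\Omega\times\R^3$ for which every norm $\nm{\p^\alpha_{x,v}f}_m$ is bounded uniformly in $\e$. Set
\[
\sA=\Big(v\otimes v-\frac{|v|^2}3I\Big)\sm,\quad\sB=\frac{|v|^2-5}{2}\,v\sm,\quad\nu_*=\frac1{10}\sum_{i,j}(\sA_{ij},L^{-1}\sA_{ij}),\quad\kappa_*=\frac2{15}\sum_i(\sB_i,L^{-1}\sB_i).
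\]
Let $\chi=\chi_U+c\sm$, with $c$ constant and $\nx\cdot u=0$. Then $v\cdot\nx\chi=\sA:\nx u+\sB\cdot\nx\theta\in\N^\perp$. As in \cite{BGL}, the identity $2\Gamma(f_0,\chi)=L(f_0\chi/\sm)$ shows that $\varphi=L^{-1}(2\Gamma(f_0,\chi)-v\cdot\nx\chi)$ satisfies
\begin{equation}\label{moments}
\begin{aligned}
(\sA,\varphi)&=u_0\otimes u+u\otimes u_0-\tfrac23(u_0\cdot u)I-\nu_*(\nx u+\nx u^T),\\
(\sB,\varphi)&=\tfrac52(u_0\theta+u\theta_0-\kappa_*\nx\theta).
\end{aligned}
\end{equation}

\begin{lemma}\label{interior corrector}
Let $b\in\cI$ with $Pb=0$. Let $\bar U=(\bar u,\bar\theta)$ be bounded in $C^\infty(\p\Omega)$, with $\int_{\p\Omega}\bar u\cdot n=0$. Then $\bar U$ has an extension $U$, bounded in $C^\infty(\overline\Omega)$, with the following property. For any bounded constant $c$ there is $\varphi\in\cI$ such that $\chi=\chi_U+c\sm$ satisfies
\[
v\cdot\nx\chi+L\varphi-2\Gamma(f_0,\chi)=b,\qquad P(v\cdot\nx\varphi)=0.
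\]
\end{lemma}
\begin{proof}
By nondegeneracy, the Fredholm alternative and elliptic regularity \cite{Galdi}, the system
\begin{equation}\label{linear nsf}
\left\{\begin{aligned}
&u_0\cdot\nx u+u\cdot\nx u_0-\nu_*\Delta u+\nx\pi=-\nx\cdot(\sA,L^{-1}b),\qquad\nx\cdot u=0,\\
&u_0\cdot\nx\theta+u\cdot\nx\theta_0-\kappa_*\Delta\theta=-\tfrac25\nx\cdot(\sB,L^{-1}b),\qquad U|_{\p\Omega}=\bar U,
\end{aligned}\right.
\end{equation}
has a unique solution with $\int_\Omega\pi=0$, and it is bounded in $C^\infty(\overline\Omega)$. Take
\[
\varphi=L^{-1}\big(b+2\Gamma(f_0,\chi)-v\cdot\nx\chi\big)+\big(\pi+\tfrac23u_0\cdot u\big)\sm.
\]
Then $v\cdot\nx\varphi$ is orthogonal to $\sm$, because $(v\sm,\varphi)=0$. It is orthogonal to $v\sm$ and $(|v|^2-5)\sm$ by \eqref{moments} and \eqref{linear nsf}.
\end{proof}

\subsection{Local Coordinate System}

Fix $d_0>0$ such that $x=y+dn(y)$ defines smooth coordinates for $0\le d\le2d_0$, and let $\psi(d)=\vartheta(2d/d_0)$. Cover $\p\Omega$ by finitely many charts $(y_1,y_2)$, each with an orthonormal tangent frame $e_1,e_2$. Write $v=p_1e_1+p_2e_2+\xi n$. Since $L$ and $\Gamma$ commute with orthogonal transformations, they do not depend on $y$ in the variables $(p,\xi)$.

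Let $H(y)$ be the matrix of $-\mathrm dn$ in this frame. It is symmetric and positive definite. Put $H_d=H(I-dH)^{-1}$. Along a straight line with velocity $v$,
\[
\dot d=\xi,\qquad\dot y=(I-dH)^{-1}p,\qquad\dot\xi=-p\cdot H_dp,\qquad\dot p=\xi H_dp+\varpi(\dot y)p^\perp,
\]
where $\dot y$ is expressed in the frame and $\varpi$ is its connection form. Therefore
\begin{equation}\label{local}
v\cdot\nx=\xi\p_d-(1+d\beta)(p\cdot Hp)\p_\xi+W,
\end{equation}
where $\beta=(p\cdot HH_dp)/(p\cdot Hp)$ is a smooth function of $(y,d,\arg p)$. The field $W$ is a combination of $\p_{y_1}$, $\p_{y_2}$, $p\cdot\nabla_p$ and $p^\perp\cdot\nabla_p$. Its coefficients are linear in $(|p|,\xi)$ and smooth in $(y,d,\arg p)$.

\subsection{Boundary Layer Expansion with Geometric Correction}

Let $\R^3_*=\{p\ne0,\ \xi\ne0\}$. On $\{\eta>0,\ v\in\R^3_*\}$, the fields \eqref{fields} are the coordinate derivatives in $(y,\ln\eta,\ln|\xi|,\ln|p|,\arg p)$. Let $a_0>0$ be the constant fixed in Section 3. We define three classes of $\e$-dependent functions, with all bounds uniform in $\e$.
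\begin{itemize}
\item $\cK$ consists of the functions $g(y,\eta,v)$, smooth on this set, for which $\nm{\ue^{a\eta}Z^\alpha g}_m$ is bounded for all $\alpha$, all $m$ and all $a<a_0$.
\item $\cK_c$ consists of those $g\in\cK$ that vanish for $\e\eta\ge d_0$. We regard them as functions on $\Omega\times\R^3$.
\item $\cW$ consists of the functions $h(y,v)$ on $\{\xi>0,\ p\ne0\}$ for which every $\nm{Z^\alpha h}_m$ is bounded.
\end{itemize}
A change of frame adds a smooth multiple of $p^\perp\cdot\nabla_p$ to $\p_{y_i}$, so the classes are globally defined. Since $\eta\p_\eta=d\p_d$, the class $\cK_c$ is stable under multiplication by smooth functions of $(y,d,\arg p)$. It is also stable under multiplication by $\eta$, $\xi$ and $|p|$. By Lemma \ref{nonlinear} below,
\begin{equation}\label{algebra}
L\cK_c\subset\cK_c,\qquad\Gamma(\cI+\cK_c,\cK_c)\subset\cK_c.
\end{equation}

Define the centrifugal force $\gamma=\e\,p\cdot H(y)p$. In the $\e$-Milne problem with geometric correction, the unknowns are a decaying function $g$ and a vector $U(y)\in\R^4$:
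\begin{equation}\label{milne}
\left\{\begin{aligned}
&\xi\p_\eta g-\gamma\p_\xi g+Lg=S\quad\text{for }\eta>0,\\
&\B(g+\chi_U)=h\quad\text{at }\eta=0.
\end{aligned}\right.
\end{equation}
For $S\in\cK$ and $h\in\cW$, Theorem \ref{milne theorem} gives a solution with $g\in\cK$, and with $U$ and $\ell g$ bounded in $C^\infty(\p\Omega)$. The vector $U$ supplies the slip velocity and the temperature jump.

\begin{lemma}\label{layer corrector}
If $S\in\cK_c$, then this solution satisfies $(\e v\cdot\nx+L)(\psi g)-S\in\e\cK_c$.
\end{lemma}
\begin{proof}
We use \eqref{local}, and substitute $\gamma\p_\xi g=\xi\p_\eta g+Lg-S$ in the term containing $\beta$. For $v\in\R^3_*$ this gives
\[
(\e v\cdot\nx+L)(\psi g)-S=\e\Big(\eta\,\frac{\psi-1}{d}S+\psi Wg+\psi'\xi g-\psi\beta\big(\xi\,\eta\p_\eta g+\eta Lg-\eta S\big)\Big).
\]
Every term in the parentheses belongs to $\cK_c$. Along almost every line we have $p\neq0$, so $\xi$ is strictly decreasing while $d<2d_0$. By Theorem \ref{milne theorem}, $g$ is continuous across $\xi=0$. Hence $\psi g$ is absolutely continuous along almost every line, and there is no singular term on $\{\xi=0\}$.
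\end{proof}

\subsection{Matching of Interior Solution and Boundary Layer}\label{sec matching}

Let $J(h)=\int_{\xi>0}h\sm\,\xi\ud v$. The definitions of $\B$ and $M^\e$ give
\begin{equation}\label{flux}
J(\B f)=(\xi\sm,f),\qquad J(r^\e)=0.
\end{equation}
By the divergence theorem, we obtain the mass identity
\begin{equation}\label{mass}
\iint_{\Omega\times\R^3}E(f)\sm=-\e\int_{\p\Omega}J(E_w(f)).
\end{equation}

\begin{theorem}\label{approximate}
For every $k\ge1$ there is $f^{(k)}\in f_0+\e\cI+\e\cK_c$ such that
\begin{equation}\label{residual}
E(f^{(k)})=-\e^k(S_k+\e b_k),\qquad E_w(f^{(k)})=-\e^kh_k,\qquad[f^{(k)}]=O(\e^k),
\end{equation}
where $S_k\in\cK_c$, $h_k\in\cW$, $b_k\in\cI$ and $Pb_k=0$.
\end{theorem}
\begin{proof}
We argue by induction on $k$.

\emph{Step 1: Construction of $f^{(1)}$.} Let $f^{(1)}=f_0+\e\varphi_0$, with
\[
\varphi_0=L^{-1}\big(\Gamma(f_0,f_0)-v\cdot\nx f_0\big)+\big(\pi_0+\tfrac13|u_0|^2\big)\sm.
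\]
The computation \eqref{moments} and the system \eqref{nsf} give $P(v\cdot\nx\varphi_0)=0$. Thus
\[
E(f^{(1)})=\e^2\big(v\cdot\nx\varphi_0-2\Gamma(f_0,\varphi_0)-\e\Gamma(\varphi_0,\varphi_0)\big)
\]
has the required form with $S_1=0$. Also $\B f_0=(u_w\cdot v+\frac12\theta_w(|v|^2-4))\sm$, so Taylor's formula gives $r^\e-\B f_0\in\e\cW$. This proves \eqref{residual} for $k=1$.

\emph{Step 2: Construction of $g_k$.} Suppose that $f=f^{(k)}$ is given. Let $g_k$ and $\tilde U=(\tilde u,\tilde\theta)$ solve \eqref{milne} with data $(S_k,h_k)$. We claim that the mean value $j_k$ of $\tilde u\cdot n$ over $\p\Omega$ is $O(\e)$.

Integrate \eqref{milne} against $\sm$. After an integration by parts in $\xi$, the force contributes $O(\e)$. Hence $(\xi\sm,g_k)|_{\eta=0}=-\int_0^\infty(S_k,\sm)\ud\eta+O(\e)$, and \eqref{flux} gives
\[
\tilde u\cdot n=J(h_k)+\int_0^\infty(S_k,\sm)\ud\eta+O(\e).
\]
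Next, insert \eqref{residual} into \eqref{mass}. Since $Pb_k=0$ and $\mathrm dx=\e\det(I-\e\eta H)\ud\eta\ud y$, with $\mathrm dy$ the surface measure, we get
\[
\int_{\p\Omega}\Big(J(h_k)+\int_0^\infty(S_k,\sm)\ud\eta\Big)\ud y=O(\e).
\]
The claim follows.

\emph{Step 3: Construction of $f_k$.} Apply Lemma \ref{interior corrector} with $b=b_k$ and $\bar U=(\tilde u-j_kn,\tilde\theta)$. We obtain $\chi_k=\chi_{U_k}+c_k\sm$ and $\varphi_k$, where we choose the bounded constant $c_k$ so that $[f+\e^k\chi_k]=0$. Define
\[
f_k=\chi_k+\varphi_{k-1},\qquad w=\chi_k+\e\varphi_k+\psi g_k,\qquad f^{(k+1)}=f+\e^kw.
\]

\emph{Step 4: The new residuals.} Lemma \ref{interior corrector} gives
\begin{align*}
E(f^{(k+1)})={}&\e^k\big((\e v\cdot\nx+L)(\psi g_k)-S_k\big)+\e^{k+2}v\cdot\nx\varphi_k\\
&-2\e^{k+1}\big(\Gamma(f,w)-\Gamma(f_0,\chi_k)\big)-\e^{2k+1}\Gamma(w,w).
\end{align*}
The first term is in $\e^{k+1}\cK_c$ by Lemma \ref{layer corrector}. By \eqref{algebra}, so is every collision term that contains a boundary layer. The remaining terms lie in $\e^{k+2}\cI$ and are annihilated by $P$. On the wall,
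\[
E_w(f^{(k+1)})=\e^k\big(-j_k\B(\xi\sm)+\e\B\varphi_k-\e r^\e\ell w\big)\in\e^{k+1}\cW.
\]
Finally, $[\psi g_k]=O(\e)$ gives $[f^{(k+1)}]=O(\e^{k+1})$.
\end{proof}

By construction, $f_k\in\cI$, $g_k\in\cK$, and
\begin{equation}\label{partial sums}
f^{(k)}=f_0+\sum_{i=1}^{k-1}\e^i(f_i+\psi g_i)+\e^k\varphi_{k-1}.
\end{equation}

\section{Regularity of $\e$-Milne Problem with Geometric Correction}

\begin{theorem}\label{milne theorem}
There are $a_0,\e_0>0$ with the following property. For $S\in\cK$, $h\in\cW$ and $0<\e\le\e_0$, the problem \eqref{milne} has a unique solution $(g,U)$ with $\nm{\ue^{a_0\eta/2}g}_3<\infty$. We have $g\in\cK$, and $U$ and $\ell g$ are bounded in $C^\infty(\p\Omega)$ uniformly in $\e$. For $\eta>0$ and $p\ne0$, the function $g$ is continuous across $\xi=0$.
\end{theorem}

In particular, every tangential derivative $\p_y^\alpha g$ is bounded and decays exponentially, uniformly in $\e$. We require $4a_0|v|\le\nu(v)$, and we reduce $a_0$ further in Lemma \ref{flat}. For $m\ge\max(j,3)$ we use the norms
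\[
\nm g_{j,m,a}=\sum_{|\alpha|\le j}\nm{\ue^{a\eta}Z^\alpha g}_{m-|\alpha|},
\]
with weak derivatives on $\{\eta>0,\ v\in\R^3_*\}$. For boundary data we omit $\eta$ and $a$. When $y$ is frozen, we omit $\p_y$ from $Z$ and denote the resulting Banach space by $X_{j,m,a}$.

\subsection{Estimates of the Collision Operator}

\begin{lemma}\label{kernel}
For $0<\delta<1$ we can write $K=K_\delta+K^\delta$, where $K^\delta$ has a kernel $k^\delta\in C_c^\infty(\R^3\times\{\xi'\ne0\})$. The operator $K_\delta$ is bounded on $L^2(\R^3)$ and for each norm $\nm\cdot_{j,m,a}$, and each of these operator norms tends to $0$ as $\delta\to0$.
\end{lemma}
\begin{proof}
Put $\rho=|v-v'|$ and $\tau=(v+v')\cdot(v-v')/\rho$. By \cite{CIP}, $K=K_2-K_1$ has the kernel
\[
k(v,v')=C_2\rho^{-1}\ue^{-(\rho^2+\tau^2)/8}-C_1\rho\,\ue^{-(|v|^2+|v'|^2)/4},
\]
and $\tilde k=\rho^{-1}\ue^{-(\rho^2+\tau^2)/16}$ obeys Grad's estimate
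\begin{equation}\label{grad}
\int_{\R^3}\tilde k(v,v')\frac{\br v^m}{\br{v'}^m}\ud v'\le\frac{C_m}{\br v}.
\end{equation}
Let $k^\delta=\vartheta_\delta k$ and $k_\delta=k-k^\delta$, where
\[
\vartheta_\delta=\big(1-\vartheta(\rho/\delta)\big)\big(1-\vartheta(|\xi'|/\delta)\big)\vartheta(\delta|v|)\vartheta(\delta|v'|).
\]
A velocity field $Z$ in \eqref{fields} is linear. Let $\tilde Z=Z+Z'$ act on both $v$ and $v'$. A linear change of variables gives
\begin{equation}\label{commutator}
Z\int k_\delta f\ud v'=\int\Big(\big((\tilde Z+\operatorname{div}Z)k_\delta\big)f+k_\delta Z'f\Big)\ud v'.
\end{equation}
We have $|\tilde Z^\alpha\rho|\lesssim\rho$, $|\tilde Z^\alpha\tau|\lesssim|v+v'|$, and $|\tilde Z^\alpha\vartheta_\delta|\lesssim1$ uniformly in $\delta$. Hence
\[
|\tilde Z^\alpha k_\delta|\lesssim\br v^{|\alpha|}\tilde k\,\mathbf 1_{\{\vartheta_\delta\ne1\}}.
\]
The factor $\br v^{|\alpha|}$ is compensated by the stronger weights on lower derivatives in $\nm\cdot_{j,m,a}$. When restricted to $\{\vartheta_\delta\ne1\}$, the integral \eqref{grad} tends to $0$ uniformly in $v$. This follows from \eqref{grad} for large $v$ and from uniform integrability for bounded $v$. The $L^2$ statement follows from Schur's test.
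\end{proof}

\begin{lemma}\label{nonlinear}
Let $\mathscr C$ be the Fr\'echet space of smooth functions on $\R^3_*$ with all norms $\nm{Z^\alpha f}_m$ finite. Then $\Gamma:\mathscr C\times\mathscr C\to\mathscr C$ is continuous. Consequently \eqref{algebra} holds.
\end{lemma}
\begin{proof}
The loss terms are multiples of $f(v)\int|v-v'|\sqrt{\mu(v')}g(v')\ud v'$ and of its symmetric counterpart. They are handled as in \eqref{commutator}, since $|\tilde Z^\alpha\rho|\lesssim\rho$. The same argument gives
\begin{equation}\label{nu}
|Z^\alpha\nu|\lesssim\nu.
\end{equation}
We treat the gain term in three steps.

\emph{Step 1: Carleman representation.} Let
\[
c=(v'-v)\cdot(v''-v)=(p'-p)\cdot(p''-p)+(\xi'-\xi)(\xi''-\xi),
\]
and define
\[
\mathcal G[\Phi](v)=\iint\delta(c)\,\Phi(v,v',v'')\ud v'\ud v''=\int_{\R^3}\frac1{|z|}\int_{z^\perp}\Phi(v,v+z,v+z')\ud z'\ud z.
\]
Let $\mathscr A$ be the space of smooth functions on $(\R^3_*)^3$ all of whose derivatives by the fields $Z$, $Z'$, $Z''$ in the three variables are bounded and rapidly decreasing. For $\Phi\in\mathscr A$, every norm $\nm{\mathcal G[\Phi]}_m$ is bounded by a seminorm of $\Phi$. Carleman's representation reads $\Gamma^+(f,g)=\mathcal G[\Phi]$, with
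\[
\Phi=\sqrt{\mu(v'+v''-v)}\,\big(f(v')g(v'')+g(v')f(v'')\big).
\]
This function is in $\mathscr A$, because $\br v\lesssim\br{v'}\br{v''}\br{v'+v''-v}$. By induction, it suffices to show that $Z\mathcal G[\Phi]=\mathcal G[\Phi_Z]$ for a continuous linear map $\Phi\mapsto\Phi_Z$ on $\mathscr A$.

\emph{Step 2: Linear lifts.} Suppose that $Y$ is a linear vector field on $(\R^3)^3$ whose $v$-component is $Z$, and that $Yc$ is a constant multiple of $c$. Its flow multiplies $\delta(c)\ud v'\ud v''$ by $\ue^{C_Yt}$ for a constant $C_Y$. Therefore
\begin{equation}\label{lift}
Z\mathcal G[\Phi]=\mathcal G[Y\Phi+C_Y\Phi],
\end{equation}
provided $\Phi$ is smooth along almost every orbit and $Y\Phi\in\mathscr A$. For the rotation $p^\perp\cdot\nabla_p$ and the dilation $p\cdot\nabla_p+\xi\p_\xi$, we take $Y=Z+Z'+Z''$.

\emph{Step 3: The field $\xi\p_\xi$.} Let $Y_0=\xi\p_\xi+\xi'\p_{\xi'}+\xi''\p_{\xi''}$, and consider
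\begin{align*}
Y_1&=Y_0+2(p'-p)\cdot\nabla_{p'},&t_1&=|p|/|p'|,&Y_3&=Y_0-2(\xi'-\xi)\p_{\xi'},&t_3&=|\xi|/|\xi'|,\\
Y_2&=Y_0+2(p''-p)\cdot\nabla_{p''},&t_2&=|p|/|p''|,&Y_4&=Y_0-2(\xi''-\xi)\p_{\xi''},&t_4&=|\xi|/|\xi''|.
\end{align*}
Then $Y_1c=Y_2c=2c$ and $Y_3c=Y_4c=0$. On $\{t_i\le4\}$, the field $Y_i$ is a combination of $Z,Z',Z''$ whose coefficients are bounded together with all their derivatives by these fields. For instance, $Y_3=Y_0-2(1-\xi/\xi')\xi'\p_{\xi'}$, and
\[
p\cdot\nabla_{p'}=\frac{p\cdot p'}{|p'|^2}\,p'\cdot\nabla_{p'}+\frac{p\cdot p'^\perp}{|p'|^2}\,p'^\perp\cdot\nabla_{p'}.
\]
On $\{c=0\}$, conservation of energy gives $|v|^2\le|v'|^2+|v''|^2$. Hence $|p|^2\le|p'|^2+|p''|^2$ or $\xi^2\le\xi'^2+\xi''^2$, and so $\min_it_i\le\sqrt2$. It follows that the functions
\[
\Phi_i=\Phi\,\vartheta(t_i/2)\prod_{l<i}\big(1-\vartheta(t_l/2)\big)\in\mathscr A
\]
add up to $\Phi$ on $\{c=0\}$, and that $Y_i\Phi_i\in\mathscr A$. Along an orbit of $Y_i$ starting in $(\R^3_*)^3$, only the denominator of $t_i$ can reach zero, and $\Phi_i$ vanishes near such points. We apply \eqref{lift} to each pair $(Y_i,\Phi_i)$ and sum. This proves the continuity of $\Gamma$.

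The fields $\p_y$ and $\eta\p_\eta$ act on $\Gamma$ by the Leibniz rule, and $L=-2\Gamma(\sm,\cdot)$. This gives \eqref{algebra}.
\end{proof}

\subsection{Estimates along Characteristics}

Let $g=T^\e(q,h)$ be the bounded solution of
\[
\xi\p_\eta g-\gamma\p_\xi g+\nu g=q,\qquad g|_{\eta=0,\,\xi>0}=h.
\]
The backward characteristic through $(\eta,\xi)$ is $\tilde\xi=\xi+\gamma s$, $\tilde\eta=\eta-\xi s-\gamma s^2/2$. For $\gamma>0$, it reaches the wall at a time $s_b$, with normal velocity $\zeta=(\xi^2+2\gamma\eta)^{1/2}$. With $\tilde v=(p,\tilde\xi)$ and $\Lambda(s)=\int_0^s\nu(\tilde v)\ud s'$, we have
\begin{equation}\label{mild}
T^\e(q,h)=h(y,p,\zeta)\ue^{-\Lambda(s_b)}+\int_0^{s_b}q(y,\tilde\eta,\tilde v)\ue^{-\Lambda(s)}\ud s.
\end{equation}

\begin{lemma}\label{characteristics}
For $0<\e\le1$ and $0\le a\le a_0$,
\[
\nm{T^\e(q,h)}_{j,m,a}\le C(j,m)\big(\nm q_{j,m,a}+\nm h_{j,m}\big),
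\]
both with $y$ frozen and with $y$-derivatives included. The trace at $\eta=0$ obeys the same bound. If $q\in\cK$ and $h\in\cW$, then $T^\e(q,h)$ is continuous across $\xi=0$ for $\eta>0$ and $p\ne0$.
\end{lemma}
\begin{proof}
By approximation we may assume that $q$ and $h$ are smooth. Call a positive function $\phi$ \emph{tame} if $|Z^\alpha\phi|\le C_\alpha\phi$ for all $\alpha$. Sums, products and real powers of tame functions are tame. The constants $C_\alpha$ do not change under multiplication by a positive number or integration over a parameter. The functions $\eta$ and $|\xi|$ are tame. Since $H$ is positive definite, $\gamma$ is tame uniformly in $\e$, and so is $\zeta$.

We parametrize the characteristic by $t\in(0,1)$.

\emph{Region I: $\xi>0$.} There is a single arc,
\[
s=\frac{2t\eta}{\zeta+\xi},\qquad\tilde\xi=(1-t)\xi+t\zeta,\qquad\tilde\eta=(1-t)\,\eta\,\frac{\zeta+\tilde\xi}{\zeta+\xi}.
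\]

\emph{Region II: $\xi<0$.} We cut the characteristic at $\tilde\xi=0$. The two arcs are
\begin{align*}
s&=\frac{t|\xi|}\gamma,&\tilde\xi&=(1-t)\xi,&\tilde\eta&=\eta+t(2-t)\frac{\xi^2}{2\gamma},\\
s&=\frac{|\xi|+t\zeta}\gamma,&\tilde\xi&=t\zeta,&\tilde\eta&=(1-t^2)\frac{\zeta^2}{2\gamma}.
\end{align*}

On each arc, $\p_ts$, $|\tilde\xi|$ and $\tilde\eta$ are tame uniformly in $t$ and $\e$. The chain rule in logarithmic coordinates gives
\[
\big|Z^\alpha\big(q(y,\tilde\eta,\tilde v)\big)\big|\lesssim\sum_{|\alpha'|\le|\alpha|}|Z^{\alpha'}q|(y,\tilde\eta,\tilde v),
\]
and similarly for $h(y,p,\zeta)$. By \eqref{nu}, $\nu(\tilde v)$ is tame. Hence $\Lambda$ is tame at fixed $t$, and $|Z^\alpha\ue^{-\Lambda}|\lesssim(1+\Lambda)^{|\alpha|}\ue^{-\Lambda}$. For the weights we use
\[
a|\eta-\tilde\eta|\le\Lambda/4,\qquad\br v\le\br{\tilde v}+\gamma s\lesssim\br{\tilde v}(1+\Lambda),
\]
where the last inequality follows from $\Lambda\gtrsim|p|s$. We now write \eqref{mild} as an integral in $t$ and differentiate. The estimate follows because
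\[
(1+\Lambda(s_b))^{j+m}\ue^{-\Lambda(s_b)/2}+\int_0^{s_b}(1+\Lambda)^{j+m}\ue^{-\Lambda/2}\ud s\lesssim1.
\]
The formulas of Region II remain valid at $\eta=0$, which gives the bound for the trace. As $\xi\uparrow0$, the first arc of Region II shrinks to a point, and the second tends to the arc of Region I with $\xi=0$. This proves continuity.
\end{proof}

\subsection{Well-Posedness and Decay}

We use the theorem of Bardos, Caflisch and Nicolaenko \cite{BCN}; see also \cite{CGS}. \emph{There is $a_*>0$ such that, whenever $\nu^{1/2}h\in L^2(\{\xi>0\})$, the equation $\xi\p_\eta G+LG=0$ on $\eta>0$ has a solution with incoming data $h$ and zero mass flux $(\xi\sm,G)$. For some $G_\infty\in\N$ it satisfies $|G_\infty|+\nm{\ue^{a_*\eta}(G-G_\infty)}_{L^2}\lesssim\nm h_\nu$.} We need an $L^\infty$ version with a source and no loss in the decay rate.

\begin{lemma}\label{flat}
Let $a_0$ be small and $a\in[a_0/2,a_0]$. For $S\in X_{0,3,a}$ and $\nm h_3<\infty$, the problem \eqref{milne} with $\gamma=0$ has a unique solution $(g,U)\in X_{0,3,a}\times\R^4$. Uniformly in $a$, it satisfies $\nm g_{0,3,a}+|U|\lesssim\nm S_{0,3,a}+\nm h_3$.
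\end{lemma}
\begin{proof}
We take $2a_0\le a_*$.

\emph{Step 1: From $L^2$ to $L^\infty$.} Let $\xi\p_\eta g+Lg=S$, either on $\R$ or on $\R_+$ with incoming data $h$. For $0\le\sigma\le2a_0$ we claim that
\begin{equation}\label{upgrade}
\nm{\ue^{\sigma\eta}g}_3\lesssim\nm{\ue^{\sigma\eta}g}_{L^2}+\nm{\ue^{\sigma\eta}S}_{L^2}+\nm{\ue^{\sigma\eta}S}_3+\nm h_3.
\end{equation}
Indeed, $\p_\eta K^\delta g=K^\delta(\xi^{-1}(S-Lg))$. By the Sobolev inequality in $\eta$, the two $L^2$ norms control $\nm{\ue^{\sigma\eta}K^\delta g}_3$. Moreover $g=T^0(K_\delta g+K^\delta g+S,h)$. For small $\delta$, the map $g\mapsto T^0(K_\delta g,0)$ is a contraction for both weighted norms. Its Neumann series gives \eqref{upgrade}.

\emph{Step 2: The source on the whole line.} Let $\operatorname{Re}z\in[-3a_0,-a_0/8]$ and $(z\xi+L)G=\hat S$, with $\nu G\in L^2(\R^3)$. Write $G=\chi+w$ with $\chi=PG$, and let $|\cdot|$ be the norm of $L^2(\R^3)$. We have
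\[
P(\xi G)=z^{-1}P\hat S,\qquad(\xi G,G)=(\xi w,w)-(\xi\chi,\chi)+2\operatorname{Re}(\xi G,\chi).
\]
Since $P\xi P$ is symmetric on the finite-dimensional space $\N$,
\[
|(\xi\chi,\chi)|\le C|P(\xi\chi)|^2\le C\big(|w|^2+|z|^{-2}|\hat S|^2\big).
\]
Test the equation with $G$ and take the real part. For small $a_0$, the terms $Ca_0(\nu w,w)$ are absorbed by $(LG,G)$. We fix such an $a_0$ and obtain $|w|^2\lesssim|\hat S|^2+|\hat S||\chi|$. Testing with $\xi\chi$ and dividing by $z$ gives $|\chi|\lesssim|w|+|\hat S|$. Hence $|G|\lesssim|\hat S|$, uniformly in $z$.

The operator $z\xi+L$ is a compact perturbation of the invertible operator $z\xi+\nu$. It is therefore invertible, and its inverse is bounded and holomorphic in the strip. Let $S_i=S\mathbf 1_{[i,i+1)}(\eta)$ for $i\ge0$. The Laplace transform gives a solution $g_i$ on $\R$ with source $S_i$, such that $\nm{\ue^{\sigma\eta}g_i}_{L^2}\lesssim\nm{\ue^{\sigma\eta}S_i}_{L^2}$ for both $\sigma=a_0/4$ and $\sigma=2a_0$. By \eqref{upgrade},
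\[
\br v^3\ue^{a\eta}|g_i|\lesssim\ue^{-a_0|\eta-i|/4}\nm S_{0,3,a}.
\]
Thus $g_S=\sum_ig_i$ solves the equation with source $S$, and $\nm{g_S}_{0,3,a}\lesssim\nm S_{0,3,a}$.

\emph{Step 3: The boundary condition.} Let $h'=h-\B g_S$. Apply the theorem of \cite{BCN} to the data $h'-J(h')\xi\sm$, and add $J(h')\xi\sm$ to the solution. We get a solution $G$ of the homogeneous equation with incoming data $h'$ and mass flux $J(h')$. Hence $\ell G=0$ and $\B G=h'$. Write its limit as $G_\infty=\chi_U+c\sm$, and note that $\B\sm=0$. Then $g=g_S+G-G_\infty$ and $U$ solve the problem. The estimate follows from \eqref{upgrade}.

\emph{Step 4: Uniqueness.} Let $S=0$, $h=0$ and $G=g+\chi_U$. The condition $\B G=0$ and the Cauchy--Schwarz inequality give $(\xi G,G)\le0$ at $\eta=0$. At infinity, $(\xi\chi_U,\chi_U)=0$. The energy identity then forces $LG=0$. So $G$ is independent of $\eta$, and $g=0$. Finally, $\B\chi_U=0$ implies $U=0$.
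\end{proof}

We now freeze $y$ and rewrite \eqref{milne}. For $z=(q,\lambda,U)\in X_{0,3,a}\times\R\times\R^4$, set
\[
g[z]=T^\e(q,\lambda\sm-\B\chi_U),\qquad\Psi^\e_yz=\big(q-Kg[z],\ \lambda-\ell g[z]\big)\in X_{0,3,a}\times\R.
\]
Through $q=Kg$ and $\lambda=\ell g$, the problem \eqref{milne} is equivalent to
\begin{equation}\label{reformulation}
g=T^\e(S,h)+g[z],\qquad\Psi^\e_yz=\big(KT^\e(S,h),\ \ell T^\e(S,h)\big).
\end{equation}

\begin{lemma}\label{invertible}
There is $\e_0>0$ such that $\Psi^\e_y$ is invertible, with inverse bounded uniformly in $\e\le\e_0$, $y\in\p\Omega$ and $a\in[a_0/2,a_0]$.
\end{lemma}
\begin{proof}
The equation $\Psi^0z=(S,c)$ says that $(g[z],U)$ solves the flat problem with data $(S,c\sm)$. So $\Psi^0$ is invertible by Lemma \ref{flat}. It suffices to prove that $\Psi^\e_y\to\Psi^0$ in operator norm, uniformly in $y$ and $a$.

Let $\nm q_{0,3,a}+\nm h_3\le1$, $g=T^\e(q,h)$ and $D=g-T^0(q,h)$. By bounded almost everywhere approximation, we may assume that $q$ and $h$ are smooth with compact support. Then $\nm g_{0,3,a}+\nm D_{0,3,a}\lesssim1$, and $D=T^0(\gamma\p_\xi g,0)$. Thus
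\[
K^\delta D(\eta,v)=\int_0^\infty\!\!\int_{(\eta-\eta')\xi'>0}\frac{k^\delta(v,v')}{|\xi'|}\,\ue^{-\nu(v')|\eta-\eta'|/|\xi'|}\,\gamma(p')\,\p_{\xi'}g(\eta',v')\ud v'\ud\eta'.
\]
We integrate by parts in $\xi'$. There is no boundary term, since $k^\delta$ vanishes near $\xi'=0$. The new kernel has compact support in $(v,v')$ and is bounded by $C_\delta\e\,\ue^{-3a_0|\eta-\eta'|}$. By Lemma \ref{kernel},
\[
\nm{KD}_{0,3,a}\le o(1)+C_\delta\e,
\]
where $o(1)\to0$ as $\delta\to0$. The same bound holds for $\ell D$: split the weight $\sm|\xi|\mathbf 1_{\xi<0}$ into a function in $C_c^\infty(\{\xi<0\})$ and a function that is small in $L^1$. We conclude by letting $\e\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Estimate of Derivatives}

\begin{proof}[Proof of Theorem \ref{milne theorem}]
Existence and uniqueness follow from \eqref{reformulation} and Lemma \ref{invertible}. By uniqueness, the solutions in different charts agree. Let $X_\infty$ be the Fr\'echet space $\bigcap X_{j,m,a}$, where the intersection is over all $j$, $m$ and $a\in[a_0/2,a_0)$.

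\emph{Step 1: Gain of one derivative.} Let $g=T^\e(q,0)$. Using its equation and integrating by parts, we find
\[
\eta\p_\eta K^\delta g=\eta\int\Big(\frac{k^\delta}{\xi'}(q-\nu g)-\gamma\,\p_{\xi'}\Big(\frac{k^\delta}{\xi'}\Big)g\Big)\ud v'.
\]
Velocity derivatives of $K^\delta g$ fall on $k^\delta$, and the factor $\eta$ costs an arbitrarily small part of the decay rate. Hence Lemma \ref{characteristics} gives, for $j\ge1$ and $a<a'<a_0$,
\begin{equation}\label{gain}
\nm{K^\delta g}_{0,m,a}\le C_\delta\nm q_{0,3,a},\qquad\nm{K^\delta g}_{j,m,a}\le C_\delta\nm q_{j-1,m,a'}.
\end{equation}

\emph{Step 2: Normal and velocity derivatives.} Let $\Psi^\e_yz=(G,c)$ with $G\in X_\infty$. Lemma \ref{invertible} bounds $\lambda$, $U$ and every $\nm q_{0,3,a}$. The first equation reads
\[
q-K_\delta T^\e(q,0)=G+KT^\e(0,\lambda\sm-\B\chi_U)+K^\delta T^\e(q,0).
\]
Given $(j,m,a)$, choose $\delta$ so that $q\mapsto K_\delta T^\e(q,0)$ has norm at most $\frac12$ on both $X_{j,m,a}$ and $X_{0,3,a}$. By Lemmas \ref{kernel} and \ref{characteristics}, this choice is independent of $\e$ and $y$. By \eqref{gain} and induction on $j$, the right side is bounded in $X_{j,m,a}$. The Neumann series then converges in $X_{j,m,a}$, and its sum is $q$ by uniqueness in $X_{0,3,a}$. Thus the maps
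\[
(\Psi_y^\e)^{-1}:X_\infty\times\R\to X_\infty\times\R^5
\]
are equicontinuous for $\e\le\e_0$ and $y\in\p\Omega$. No further restriction on $\e_0$ was needed.

\emph{Step 3: Tangential derivatives.} We now apply Lemma \ref{characteristics} with $y$-derivatives. It shows that $y\mapsto\Psi_yz$ is smooth for $z\in X_\infty\times\R^5$, and that each family $\p_y^\alpha\Psi_y$ is equicontinuous on this space. It also shows that the right side $\mathcal R(y)$ of the second equation in \eqref{reformulation} is smooth with values in $X_\infty\times\R$, with bounds uniform in $\e$. The solution satisfies
\[
z(y')-z(y)=\Psi_{y'}^{-1}\big(\mathcal R(y')-\mathcal R(y)-(\Psi_{y'}-\Psi_y)z(y)\big).
\]
By Step 2, $z$ is continuous. The same identity with $\mathcal R$ constant shows that $\Psi_y^{-1}$ is strongly continuous in $y$. Difference quotients therefore converge, and
\[
\p_{y_i}z=\Psi_y^{-1}\big(\p_{y_i}\mathcal R-(\p_{y_i}\Psi_y)z\big).
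\]
By induction, every $\p_y^\alpha z$ exists and is bounded in $X_\infty\times\R^5$ uniformly in $\e$. So $q\in\cK$, and $\lambda=\ell g$ and $U$ are bounded in $C^\infty(\p\Omega)$. A last application of Lemma \ref{characteristics} gives $g\in\cK$ and the continuity across $\xi=0$.
\end{proof}

\section{Remainder Estimate}

For a given function $\bar f$, we consider
\begin{equation}\label{remainder}
\left\{\begin{aligned}
&\e v\cdot\nx R+LR+\e^2[R]\sm-2\e\Gamma(\bar f,R)=S\quad\text{in }\Omega\times\R^3,\\
&\B R-\e r^\e\ell R=h\quad\text{on }\p\Omega.
\end{aligned}\right.
\end{equation}
The term $\e^2[R]\sm$ removes the compatibility condition on the data. Fix $m\ge3$, and write $\lambda=\ell R$ and $D=\nm{\nu^{-1}S}_m+\nm h_m$.

\begin{theorem}\label{remainder theorem}
There are $\delta_m,\e_m>0$ such that, if $\e\le\e_m$, $\nm{\bar f-f_0}_m\le\delta_m$ and $D<\infty$, then \eqref{remainder} has a unique solution with $\nm R_m<\infty$. It satisfies $\nm R_m\lesssim\e^{-4}D$.
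\end{theorem}

\subsection{$L^\infty$ Estimate}

\begin{lemma}\label{linfty}
Let $\nm{\bar f-f_0}_m\le1$ and let $\e$ be small. Every solution of \eqref{remainder} with $\nm R_m<\infty$ satisfies
\[
\nm R_m\lesssim\e^{-3/2}\nm R_{L^2}+D.
\]
If the homogeneous problem has only the zero solution, then \eqref{remainder} is solvable whenever $D<\infty$.
\end{lemma}
\begin{proof}
\emph{Step 1: Mild formulation.} Let $s_b$ be the time at which $x-\e sv$ leaves $\Omega$, and set
\[
\T(q,h)=h(x-\e s_bv,v)\ue^{-\nu s_b}+\int_0^{s_b}q(x-\e sv,v)\ue^{-\nu s}\ud s.
\]
Then $\nm{\T(q,h)}_m\le\nm{\nu^{-1}q}_m+\nm h_m$, and the same holds for the trace. With $\fa R=\T(KR,0)$ and $\fb\lambda=\T(0,\lambda\sm)$, the problem becomes
\begin{equation}\label{system}
\begin{pmatrix}R\\\lambda\end{pmatrix}=\mathbb M\begin{pmatrix}R\\\lambda\end{pmatrix}+\begin{pmatrix}G\\\ell G\end{pmatrix},\qquad\mathbb M=\begin{pmatrix}\fa&\fb\\\ell\fa&\ell\fb\end{pmatrix},
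\end{equation}
where $G=\T(S+2\e\Gamma(\bar f,R)-\e^2[R]\sm,\ h+\e r^\e\lambda)$. By \eqref{gamma bounds}, $\nm G_m\lesssim D+\e(\nm R_m+\nm\lambda_{L^\infty})$.

\emph{Step 2: Small and compact parts.} For outgoing velocities at the wall, the interior ball condition gives $\e s_b\gtrsim|\xi|/|v|^2$. Hence the norm of $\ell\fb$ on $L^\infty(\p\Omega)$ tends to $0$ with $\e$.

In $K\fa$ and $\ell\fa$, replace each $K$ by the operator $K^\delta$ of Lemma \ref{kernel}, defined in any fixed frame, and restrict the time integral to $s\ge\delta$. The norm of the error tends to $0$ with $\delta$, uniformly in $\e$. By convexity, $s<s_b$ if and only if $x-\e sv'\in\Omega$. So the remaining part of $K\fa R$ is
\[
\int_\delta^\infty\!\!\iint k^\delta(v,v')k^\delta(v',v'')\ue^{-\nu(v')s}(\mathbf 1_\Omega R)(x-\e sv',v'')\ud v''\ud v'\ud s.
\]
Substitute $x'=x-\e sv'$, whose Jacobian is $(\e s)^3$. By the Cauchy--Schwarz inequality, the integral is at most $C_\delta\e^{-3/2}\nm R_{L^2}$. Its kernel in $(x,v;x',v'')$ is continuous with compact support, so it defines a compact operator for $\nm\cdot_m$. The same argument applies to $\ell\fa$. Thus $\fa^2$ and $\ell\fa$ are each the sum of an arbitrarily small operator and a compact operator bounded by $C_\delta\e^{-3/2}\nm R_{L^2}$.

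\emph{Step 3: Synthesis.} The second row of \eqref{system} bounds $\nm\lambda_{L^\infty}$ by $C_\delta\e^{-3/2}\nm R_{L^2}+CD$ plus a small multiple of $\nm R_m$. The first row gives $R=\fa^2R+(I+\fa)(\fb\lambda+G)$. The estimate follows by absorption.

Write \eqref{system} as $(I-\mathbb M')(R,\lambda)=(\T(S,h),\ell\T(S,h))$, where $\mathbb M'=\mathbb M+O(\e)$. Each product in $\mathbb M^3$ contains a factor $\fa^2$, $\ell\fa$ or $\ell\fb$. Hence $(\mathbb M')^3$ is within distance $\frac12$ of a compact operator. The essential spectral radius of $\mathbb M'$ is then less than $1$, so $I-\mathbb M'$ is Fredholm of index zero.
\end{proof}

\subsection{$L^2$ Estimate}

\begin{proof}[Proof of Theorem \ref{remainder theorem}]
By Lemma \ref{linfty}, it suffices to prove the a priori estimate. If it fails, there is a sequence of nonzero solutions with $\e\to0$, $\nm{\bar f-f_0}_m\to0$ and $D=o(\e^4\nm R_m)$. We normalize $\nm R_{L^2}=1$. Lemma \ref{linfty} then gives $D=o(\e^{5/2})$. Integrating \eqref{remainder} against $\sm$ and using \eqref{flux}, we get $\e^2|[R]|\lesssim D$. Hence $[R]\to0$.

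\emph{Step 1: Energy estimate.} Set
\[
X=\nm{R^\perp}_\nu,\qquad Y^2=\int_{\p\Omega}\int_{\xi<0}|R-\lambda\sm|^2|\xi|.
\]
For $\xi>0$ we have $R=\lambda\sm+\e\lambda r^\e+h$. Since $J(r^\e)=0$, the boundary term in Green's identity satisfies
\[
-\int_{\p\Omega}\int_{\R^3}R^2\xi\ge Y^2-C\e^2\big(1+\nm\lambda_{L^2}^2\big).
\]
We multiply \eqref{remainder} by $R$ and use \eqref{gamma bounds} and $P\Gamma=0$. This gives
\begin{equation}\label{energy}
\e Y^2+X^2\lesssim\e X(1+X)+\e^2+\e^3\nm\lambda_{L^2}^2.
\end{equation}
The equation also gives $\nm{\nu^{-1/2}v\cdot\nx R}_{L^2}\lesssim1+X/\e$. Extend $n$ smoothly to $\overline\Omega$, and integrate $v\cdot\nx\big(\vartheta(|v|)(v\cdot n)R^2\big)$ over $\Omega\times\R^3$. We obtain
\[
\nm\lambda_{L^2}^2\lesssim Y^2+\int_{\p\Omega}\int_{\R^3}\vartheta(|v|)\xi^2R^2\lesssim Y^2+1+X/\e.
\]
Together with \eqref{energy}, this yields $X\lesssim\e$, $Y^2\lesssim\e$ and $\nm\lambda_{L^2}\lesssim1$.

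\emph{Step 2: Compactness.} Now $R$ and $\nu^{-1/2}v\cdot\nx R$ are bounded in $L^2$, and the trace of $R$ is bounded in $L^2(|\xi|\ud y\ud v)$. The averaging lemma in a convex domain \cite{GLPS} states that, under these bounds, velocity averages with compactly supported weights are bounded in $H^{1/2}(\Omega)$. Hence $PR$ is relatively compact in $L^2$. Along a subsequence,
\[
\nm{R-R_0}_\nu\to0,\qquad R_0=PR_0,\qquad\nm{R_0}_{L^2}=1,\qquad\e^{-1}R^\perp\rightharpoonup R_1.
\]
Dividing \eqref{remainder} by $\e$ and passing to the limit, we get
\begin{equation}\label{limit}
v\cdot\nx R_0+LR_1=2\Gamma(f_0,R_0).
\end{equation}

\emph{Step 3: Identification of the limit.} By \eqref{limit}, $P(v\cdot\nx R_0)=0$. This means that $R_0=\chi_U+c\sm$, with $c$ constant and $\nx\cdot u=0$. Also $\nx\theta$ and $\nx u+\nx u^T$ lie in $L^2$, so $U\in H^1(\Omega)$ by Korn's inequality. By Green's identity, the traces of $R$ converge weakly to the trace of $R_0$. Since $Y\to0$, this trace is a multiple of $\sm$ for $\xi<0$. Hence $U=0$ on $\p\Omega$.

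Let $V=(u',\theta')\in C_c^\infty(\Omega)$ with $\nx\cdot u'=0$, and test \eqref{remainder} with $\e^{-2}\chi_V$. Since $v\cdot\nx\chi_V\in\N^\perp$, the limit is
\[
\int_\Omega(\sA,R_1):\nx u'+(\sB,R_1)\cdot\nx\theta'=0.
\]
By \eqref{limit} and \eqref{moments}, $U$ is a weak solution of \eqref{linear nsf} with zero data. Nondegeneracy gives $u=0$, and then $\theta=0$. Finally $c=[R_0]=0$. This contradicts $\nm{R_0}_{L^2}=1$.
\end{proof}

\section{Diffusive Expansion}

\begin{proof}[Proof of Theorem \ref{main}]
Part (2) was proved in Section \ref{sec matching}, with any $a<a_0$.

\emph{Step 1: Existence.} Fix $m\ge3$ and $k\ge9$. We look for $f=f^{(k)}+R$, where $R$ solves \eqref{remainder} with $\bar f=f^{(k)}$ and
\[
S=-E(f^{(k)})-\e^2[f^{(k)}]\sm+\e\Gamma(R,R),\qquad h=-E_w(f^{(k)}).
\]
By Theorem \ref{approximate}, Theorem \ref{remainder theorem} and \eqref{gamma bounds}, the associated map sends the ball $\nm R_m\le\e^4$ into the ball of radius $C(\e^{k-4}+\e^5)$. Its Lipschitz constant is $O(\e)$. For small $\e$ it therefore has a fixed point, and
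\begin{equation}\label{final}
\nm{f-f^{(k)}}_m\lesssim\e^{k-4}.
\end{equation}
We have $E(f)=-\e^2[f]\sm$ and $E_w(f)=0$. The mass identity \eqref{mass} gives $[f]=0$, so $f$ solves \eqref{perturbation}.

\emph{Step 2: Uniqueness and expansion.} Let $\delta_0=\delta_3$. If $f$ and $f'$ are two solutions within distance $\delta_0$ of $f_0$, then $f-f'$ solves \eqref{remainder} with $\bar f=(f+f')/2$ and zero data. Hence $f=f'$. Let $f^\e$ be the solution obtained with $m=3$ and $k=9$. For any other pair $(m,k)$, the solution of Step 1 equals $f^\e$ when $\e$ is small. Taking $k\ge N+5$ in \eqref{final} and using \eqref{partial sums}, we obtain \eqref{expansion}.

\emph{Step 3: Nonnegativity.} In the spirit of \cite{AN}, we estimate the negative part of $F^\e=F_+-F_-$. Let $\phi=F_-/\sm$, so that $0\le\phi\le\e|f^\e|$. If $F^\e(x,v)<0$, then $\sqrt{\mu(v)}\le C\e$. Hence $\phi$ is supported in $\{|v|\ge V_\e\}$, where $V_\e\to\infty$ as $\e\to0$. For incoming velocities, $F^\e=(2\pi)^{-1/2}M^\e(1+\e\ell f^\e)>0$, so $\phi=0$ there.

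The collision frequency of $F^\e$ is $\nu(1+O(\e))\ge\nu/2$. The gain term satisfies $-Q^+(F^\e,F^\e)\le2Q^+(F_+,F_-)$, and $F_+\le\mu+\e\sm|f^\e|$. By \eqref{grad} and \eqref{gamma bounds}, along almost every characteristic we have
\[
\e v\cdot\nx\phi+\tfrac12\nu\phi\le\mathbf 1_{|v|\ge V_\e}\big(K_2\phi+2\e\Gamma^+(|f^\e|,\phi)\big)\lesssim(V_\e^{-2}+\e)\,\nu\br v^{-3}\nm\phi_3.
\]
Integration from the wall gives $\nm\phi_3\lesssim(V_\e^{-2}+\e)\nm\phi_3$. Thus $\phi=0$ for small $\e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{splitting}]
We use Borel summation. If $\tau_k\downarrow0$ fast enough, the sums
\[
f_{\rm in}=f_0+\sum_{k\ge1}\vartheta(\e/\tau_k)\e^kf_k,\qquad g_{\rm bl}=\sum_{k\ge1}\vartheta(\e/\tau_k)\e^{k-1}g_k
\]
belong to $\cI$ and $\cK$ respectively, and are asymptotic to the series without cut-offs. The decomposition then follows from \eqref{expansion}.

Suppose that $w\in\cI$ is $O(\e^\infty)$ on $\{d\ge\sqrt\e\}$. By interpolation, so are all its derivatives, with any polynomial weight. Taylor's formula along the normals extends these bounds to $\overline\Omega$. On $\{d\ge\sqrt\e\}$, every boundary layer term is $O(\e^\infty)$. The observation therefore applies to the difference of two choices of $f_{\rm in}$. By \eqref{residual}, it also applies to $w=E(f_{\rm in})$.
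\end{proof}

\end{document}
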